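# Minimal discs in hyperbolic four-space and the HOMFLYPT polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the signed count of minimal discs in $\mathbb H^4$ asymptotic to a generic knot, graded by double points, is the HOMFLYPT polynomial of the knot at $z=0$. This is the disc case of a conjecture of Fine. The same formula holds for the classical Plateau problem in convex bodies of $\mathbb R^4$. We also observe that the conjectured formula fails, as stated, in genus one.

## 1. Introduction

Fix $0<\alpha<1$ and an oriented $C^{2,\alpha}$ knot $K\subset S^3=\partial\mathbb H^4$. A *minimal disc filling $K$* is a $C^{2,\alpha}$ map $u$ from the closed disc to the closed Poincaré ball such that:

- $u$ maps the open disc conformally and harmonically to $\mathbb H^4$;
- $u$ is transverse to $S^3$ and maps the boundary to $K$ by an oriented diffeomorphism.

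Discs are taken up to conformal reparametrisation. For an immersed disc, let $d(u)$ be the signed number of double points of a generic perturbation, and let $\operatorname{ind}u$ be the Morse index of area. The disc is *nondegenerate* if it has no nonzero $L^2$ normal Jacobi field. We call $K$ *regular* if all its minimal discs are immersed and nondegenerate.

Normalise the HOMFLYPT polynomial by $a^{-1}P_{L_+}-aP_{L_-}=zP_{L_0}$ and $P_{\rm unknot}=1$. Define $p_K\in\mathbb Z[q^{\pm1}]$ by $p_K(a^2)=P_K(a,0)$.

### Previous results

Anderson [An] proved that $K$ bounds an area-minimising current, without control of its topology. In $\mathbb R^n$, $n\ge4$, a generic curve bounds finitely many minimal discs, and their ungraded signed count is $1$ (Böhme–Tromba [BT], Tromba [T]). White [W] developed a general degree theory, and Alexakis–Mazzeo [AM] developed one in $\mathbb H^3$.

Fine [F] showed that the signed count of minimal discs filling $K$, graded by $d$, is a knot invariant, and computed it for the unknot. By analogy with the holomorphic curve counts of Ekholm–Shende [ES], he proposed a relation with $P_K$. Schettini Gherardini and Usula [SU] give numerical evidence for discs, and state the conjecture as follows.

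> **Fine's conjecture.** For generic $K$, the signed count of minimal surfaces of genus $g$ and self-intersection number $d$ filling $K$ is the coefficient of $z^{2g}a^{2(d+g)}$ in $P_K$.

These works construct the invariant only for $g=0$. To my knowledge it has not been computed for any nontrivial knot.

### New results

**Theorem A.** A regular knot $K\subset\partial\mathbb H^4$ is filled by finitely many minimal discs, and
$$\sum_u(-1)^{\operatorname{ind}u}\,q^{d(u)}=p_K(q).$$

**Theorem B.** Let $\Omega$ be a smooth convex body in $\mathbb R^4$ or a geodesic ball in $\mathbb H^4$. Consider smooth knots in $\partial\Omega$ not contained in a supporting hyperplane, and define nondegeneracy by Dirichlet conditions. The regular knots are open and dense, and the same formula holds for them.

At $q=1$, Theorem B reduces to the Morse equality of [T].

Fine [F] proves that the ideal boundary map on the space of minimal discs is Fredholm of index zero, and that branched discs have positive codimension. So regular knots in $\partial\mathbb H^4$ are generic. This is our only use of [F], and no proof below depends on it. We use the standard Morse sign of [W]. Fine describes signs through a determinant line, and I do not compare the two descriptions. The identity modulo 2 and the following corollary are independent of that comparison.

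**Corollary C.** Write $p_K=\sum c_dq^d$.

1. A regular $K$ is filled by at least $|c_d|$ immersed minimal discs with $d(u)=d$. For example, a regular positive $(2,2n+1)$ torus knot has at least $n+1$ with $d=n$ and at least $n$ with $d=n+1$.
2. If $K$ is regular and $p_K\ne1$, then $K$ is filled by an unstable minimal disc.
3. If $K$ is any $C^{2,\alpha}$ knot and $c_d\neq0$, then $K$ is filled by a minimal disc that is either branched, or immersed with $d(u)=d$.

**Proposition D.** The conjectured formula is false for $g=1$, whatever signs are used.

*Proof.* The figure-eight knot has $P=a^{-2}-1+a^2-z^2$. So the formula predicts an odd number of genus-one surfaces with $d=-1$ and an even number with $d=1$. Choose a representative that is generic together with its mirror image, which is again a figure-eight knot. Reflection is a bijection between their minimal surfaces and reverses $d$. This is a contradiction. ∎

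A modified formula in positive genus is not excluded, and is not addressed here.

### Method

Fine and Herfray [FH] showed that a curve at infinity determines a canonical *ambient surface*, which is asymptotically totally geodesic. We use this surface as a common collar for all minimal fillings of $K$. Truncating the collar changes neither the set of discs, nor their indices, nor their double points. This reduces Theorem A to Theorem B (§4).

In the compact problem we deform the metric to the flat one (§2). There we make the strands at a crossing straight and analyse the crossing change by Fourier series (§3). The idea that a boundary degeneration should produce the skein relation is due to [ES], in the setting of holomorphic curves.

## 2. The compact problem

### 2.1 Classical facts

In §§2–3 curves are $C^k$ for a fixed large $k$, and "smooth" means differentiable to a correspondingly high order. All curves lie in $\partial\Omega$ and are not contained in a supporting hyperplane. They are knots, immersed curves with one double point, or the cornered loops of §2.2.

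A *disc* for a curve $\gamma$ is a conformal harmonic map of finite energy, continuous on the closed disc, with boundary values $\gamma\circ\varphi$. Here $\varphi$ is continuous and monotone of degree one. We use the following facts [DH, HH].

**(F1)** A disc lies in the convex hull of its boundary. Its area is bounded in terms of $\Omega$ and the length of $\gamma$. It is smooth up to the smooth part of $\gamma$, and $\varphi$ is a homeomorphism.

**(F2)** If Jordan curves of bounded length converge uniformly to a Jordan curve, then their discs, normalised at three boundary points, subconverge uniformly. Locally, uniform convergence with bounded energy implies smooth convergence, both in the interior and along boundary arcs where the curves converge smoothly.

The strong maximum principle and Hopf's lemma, applied to supporting hyperplanes, give:

**(F3)** The interior of a disc lies in the interior of $\Omega$. Along the smooth part of its boundary the disc is immersed and transverse to $\partial\Omega$.

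Let $u$ be an immersed disc bounding a knot $K$. A nowhere-zero normal field $\nu$ of $u$ determines a framing of $K$ in $\partial\Omega$. Pushing $u$ off along $\nu$ gives
$$2d(u)=\operatorname{lk}(K,K^\nu).\tag{1}$$

At a branch point of order $m$ we have $u_\zeta=\zeta^me(\zeta)$ in a local coordinate, with $e$ smooth and nonzero. So the tangent and normal bundles extend smoothly over branch points. In curvature $-\kappa$, the index form on normal fields is
$$I(\nu)=\int|\nabla^\perp\nu|^2-|(\nabla\nu)^\top|^2+\kappa|du|^2|\nu|^2 .$$
It is invariant under conformal changes of the domain metric. Its operator $L$ has smooth coefficients, also at branch points. We write $\ker L$ for the Dirichlet kernel.

### 2.2 Corners

Here $\Omega\subset\{x_4\ge0\}\subset\mathbb R^4$, and $\partial\Omega$ contains $B_3\cap\{x_4=0\}$, where $B_r$ is the ball about the origin. A *loop* is a Jordan curve, smooth away from $0$, that meets $B_2$ in the positive $x_1$- and $x_2$-half-axes, or in the two negative ones.

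Let $S=\mathbb R\times[0,\pi/2]$, with coordinate $w=s+it$. Adding $s=\pm\infty$ with charts $e^{\mp2w}$ gives a closed disc. We parametrise discs for a loop on $S^-=S\cup\{-\infty\}$. The puncture $+\infty$ goes to the corner, and near it the side $t=0$ goes to the $x_1$-axis. Give $S^-$ a conformal metric equal to $|dw|^2$ for $s\geq-1$.

For large $s$, conformality gives the boundary conditions
$$\partial_tu^1=u^2=u^3=u^4=0\quad(t=0),\qquad u^1=\partial_tu^2=u^3=u^4=0\quad(t=\pi/2).\tag{2}$$
Under these conditions $-\partial_t^2$ has eigenvalues $n^2$, $n\ge1$. The eigenspace $E_n$ is spanned by $\cos(nt)e_1,\ \sin(nt)e_2$ for odd $n$, and by $\sin(nt)e_3,\ \sin(nt)e_4$ for even $n$. Let $\Pi_n$ be the projection onto $E_n$. A bounded harmonic map on the end satisfying (2) has the form
$$\sum_{n\ge1}e^{-ns}a_n(t),\qquad a_n\in E_n.\tag{3}$$

**Lemma 1.** For a disc bounding a loop, $a_1=\pm\beta(\cos t,\sin t,0,0)$ with $\beta>0$. The sign is that of the half-axes.

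*Proof.* The position of the boundary gives $a_1=\pm(\beta\cos t,\beta'\sin t,0,0)$ with $\beta,\beta'\ge0$. Conformality at order $e^{-2s}$ gives $\beta=\beta'$. Since $u^4>0$ in the interior, integration against $\sin2t$ shows that $a_2\ne0$. If $\beta=0$, the leading term $e^{-2s}a_2$ takes values in a line, which contradicts conformality. ∎

So the end is embedded and $d(u)$ is defined. Also $L$ is asymptotic to the Dirichlet Laplacian of the strip, so it is Fredholm and has finite Morse index. We define regularity for all three kinds of curve as before.

### 2.3 Linearisation

Let $e_\gamma$ be the unit tangent of $\gamma$, extended to a neighbourhood of each branch. Discs solve
$$u\text{ harmonic},\qquad u(\text{boundary})\subset\gamma,\qquad\langle\partial_nu,e_\gamma(u)\rangle=0.\tag{4}$$
Conversely, solutions of (4) are conformal. Indeed the Hopf differential $Q\,dw^2$, where
$$Q=|u_s|^2-|u_t|^2-2i\langle u_s,u_t\rangle,$$
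is holomorphic and real on the boundary. By (3) it has at most a simple pole at the puncture, if there is one. Reflection to the sphere shows that it vanishes.

Near a given disc, write the second condition of (4) in normal coordinates about the relevant branch of $\gamma$. Then (4) is the zero set of a smooth map of $\gamma$ and $u\in H^3$, with values in the Sobolev space $H^1\times H^{5/2}\times H^{3/2}$. Its $u$-derivative is a compact perturbation of the Laplacian with three Dirichlet conditions and one Neumann condition. It is therefore Fredholm of index zero. On the end this uses that $0$ is not an eigenvalue in (2).

Let $n_0$ be the dimension of the automorphism group of the domain: $2$ for loops and $3$ otherwise. Suppose $u$ has branch points $p_1,\dots,p_r$ of orders $m_i$, and put $m=\sum m_i$.

Following [BT], call $du(X)$ a *forced field* if $X$ is a meromorphic vector field that is tangent to the boundary, vanishes at the puncture, and has poles only at the $p_i$, of order at most $m_i$. The principal parts of $X$ can be prescribed freely. So forced fields form a space of real dimension $n_0+2m$.

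**Lemma 2.** If $(\dot\gamma,\xi)$ solves the linearisation of (4), then $\nu=\xi^\perp$ satisfies
$$L\nu=0,\qquad\nu|_\partial=\dot\gamma^\perp.\tag{5}$$
Every solution $(\dot\gamma,\nu)$ of (5) arises in this way, and it determines $\xi$ up to a forced field.

*Proof.* As above, the linearised equations imply $\dot Q=0$. A conformal immersion is harmonic exactly when it is minimal. So they are equivalent to three conditions: $\dot Q=0$, $L\nu=0$, and $\xi-\dot\gamma$ is tangent to $\gamma$ on the boundary. The equivalence extends over branch points by continuity.

Given $\nu$, write $\xi=\nu+\sigma$ with $\sigma$ tangent. After dividing by the zeros of $u_\zeta$, the equation $\dot Q=0$ reads
$$\langle e,\nabla_\zeta\sigma\rangle=\langle\nabla_\zeta e,\nu\rangle .$$
The conormal component of $\sigma$ is prescribed on the boundary. This is a Riemann–Hilbert problem. It is Fredholm, since by Lemma 1 its exponents on the end are odd integers. Its kernel consists of the forced fields. Its cokernel consists of holomorphic quadratic differentials that are real on the boundary and have at most a simple pole at the puncture, so it is zero. ∎

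### 2.4 Genericity and invariance

Let $\mathcal P$ be a separable Banach manifold of parametrised curves in $\partial\Omega$ of one of two kinds:

- all knots, in which case $J$ denotes the whole curve;
- the small deformations of a given curve supported in a nonempty finite union $J$ of arcs, which lie outside $B_2$ in the case of a loop.

The next lemma is a version of the index theorem of [BT] for our setting.

**Lemma 3.** The curves in $\mathcal P$ that bound a branched disc lie in a countable union of images of Fredholm maps of index at most $-2$. Regular curves are residual in $\mathcal P$.

*Proof.* Fix a disc $u$, and let $\mathcal J$ be the space of solutions of (5). By (F3), the fields $\dot\gamma^\perp$ are dense among normal fields supported over $J$.

*The projection $\mathcal J\to T\mathcal P$ has index zero.* Its kernel is $\ker L$. Its image is cut out by the conditions $\int_\partial\langle\dot\gamma^\perp,\nabla_n\eta\rangle=0$ for $\eta\in\ker L$. These are independent, by unique continuation from a boundary arc.

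*The map $\mathcal J\to\mathbb R^{4r}$, $\nu\mapsto(\nabla^\perp\nu(p_i))_i$, is onto.* Suppose that a linear combination $\ell$ of these first derivatives vanishes on $\mathcal J$. It vanishes on $\ker L$, so there is a distribution $G$ with $LG=\ell$ and zero boundary values. By Green's formula, $\int_\partial\langle\dot\gamma^\perp,\nabla_nG\rangle=0$ for all $\dot\gamma$ in the image of $\mathcal J$. After subtracting an element of $\ker L$, we therefore have $\nabla_nG=0$ over $J$.

By unique continuation, $G$ is supported at the $p_i$. If $G\neq0$, then $LG$ has order at least two, whereas $\ell$ has order at most one. So $\ell=0$.

*The index count.* Add the points $p_i$ to the unknowns of (4). Add $n_0$ boundary point normalisations, and the equations
$$\partial_\zeta^ju(p_i)=0,\qquad1\le j\le m_i.\tag{6}$$
These are smooth equations on the manifold of harmonic maps, by interior regularity. Their linearisations are
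$$\partial_\zeta^j\xi(p_i)+\dot p_i\,\partial^{j+1}_\zeta u(p_i).$$
We claim that they have rank at least $2m+4r$ on solutions of the linearised (4).

Consider first their components along the complex line spanned by $e(p_i)$. A forced field with a pole of order $l<m_i$ at $p_i$ has leading term $\operatorname{Re}(b\zeta^{m_i-l}e(p_i))$, with $b\in\mathbb C$ arbitrary. Such fields control the components with $j<m_i$ in a triangular way, and $\dot p_i$ controls $j=m_i$. This gives rank $2m$. For all these variations, the normal part of each equation with $j=1$ vanishes.

Next take any element of $\mathcal J$. Using forced fields, choose its lift $\xi=\nu+\sigma$ with all $\sigma(p_i)=0$. The normal parts of the equations with $j=1$ are then $\nabla_\zeta^\perp\nu(p_i)$, which are arbitrary. This adds $4r$ to the rank and proves the claim.

The normalisations add $n_0$ to the rank, because automorphisms preserve (4) and (6). By Lemma 2, the kernel of the full linearised system projects to $T\mathcal P$ with index at most
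$$(n_0+2m)+2r-(2m+4r)-n_0=-2r.$$

The full linearisation has complemented kernel and closed range of finite codimension. Project the equations onto this range and apply the implicit function theorem. The solutions then lie locally in a manifold tangent to the kernel. For each branching type, countably many such manifolds cover all normalised solutions. This proves the first assertion.

For $r=0$ these manifolds project with index zero. Over a common regular value the projections have no kernel, so $\ker L=0$ by Lemma 2. The Sard–Smale theorem completes the proof. ∎

**Proposition 4.** In Theorem B, regular knots are open and dense and have finitely many discs. The polynomial
$$N(K)=\sum_u(-1)^{\operatorname{ind}u}q^{d(u)}$$
depends only on the knot type, and not on $\Omega$ or the curvature. For the unknot, $N=1$.

*Proof.* By (F2), the discs over a compact family of knots form a compact set. By the implicit function theorem, a regular knot thus has finitely many discs. Under small changes of the knot, the body and the metric, these discs persist with the same $\operatorname{ind}$ and $d$, and no others appear. Density follows from Lemma 3.

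Suppose that $\Omega$ is strictly convex, so that every knot is allowed. We use White's degree argument [W]. Describing nearby discs as normal graphs makes the immersed discs a Banach manifold, whose projection to $\mathcal P$ has index zero. By Lemma 3 we can join two isotopic regular knots by a path $K_\tau$ that bounds no branched disc and is transverse to this projection. The discs over the path form a compact one-manifold. By (1), $d$ is constant on each component.

Orient this one-manifold by $(-1)^{\operatorname{ind}}d\tau$ at nondegenerate points. At any other point $\dim\ker L=1$, and Lyapunov–Schmidt reduction of area gives a function $f(y,\tau)$. The one-manifold is locally $\{f_y=0\}$. The index is $i_0$ where $f_{yy}>0$ and $i_0+1$ where $f_{yy}<0$. The nonzero tangent vector $(-1)^{i_0}(f_{yy}\partial_\tau-f_{y\tau}\partial_y)$ extends the orientation. Counting boundary points shows that $N$ agrees at the two ends.

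By persistence, this invariant is locally constant in the body and the metric. Strictly convex Euclidean bodies form a connected family, and they approximate every smooth convex body. Rescaled hyperbolic balls converge to the Euclidean ball as the radius tends to zero. So all the invariants agree.

Finally, a great circle of the Euclidean ball bounds only the flat disc, which is embedded and strictly stable. ∎

We will use the following lemma twice.

**Lemma 5.** Let $I_i$ be Dirichlet index forms on surfaces $\Sigma_i$, with uniformly bounded potentials. Suppose that the metrics, bundles and forms converge smoothly on compact sets to those of a complete, possibly disconnected surface $\Sigma$, whose form $I$ is nondegenerate. Suppose there are a compact $Z\subset\Sigma$ and $c>0$ such that $I_i(\nu)\ge c\|\nu\|_{L^2}^2$ whenever $\nu$ vanishes on the copy of $Z$ in $\Sigma_i$. Then for large $i$, $I_i$ is nondegenerate and has the same index as $I$.

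*Proof.* Compactly supported test fields give $\operatorname{ind}I_i\ge\operatorname{ind}I$.

Let $\nu$ be a unit eigenfield of $I_i$ with eigenvalue at most $0$. Put $f=\min(1,\operatorname{dist}(\cdot,Z)/R)$. Then
$$c\|f\nu\|^2\le I_i(f\nu)\le\int|\nabla f|^2|\nu|^2\le R^{-2}.$$
So no mass escapes. Orthonormal families of such eigenfields therefore subconverge to orthonormal eigenfields of $I$ with eigenvalues at most $0$. Hence $\operatorname{ind}I_i+\operatorname{null}I_i\le\operatorname{ind}I$ for large $i$. ∎

## 3. The skein relation

Take $\Omega$ as in §2.2. Let $\Lambda_1$ and $\Lambda_2$ be loops meeting only at $0$, along the positive and negative half-axes respectively. Their union is a smooth immersed curve $\Gamma_0$ with one double point.

Define $\Gamma_h$ by replacing the $x_2$-axis with the graph $x_3=h\psi(x_2)$. Here $\psi$ is supported in $(-2,2)$ and equals $1$ on $[-1,1]$. The two signs of small $h\neq0$ give knot types $K_+$ and $K_-$, labelled by the sign of the crossing. The oriented smoothing has components $K_1,K_2$, obtained by rounding the corners of $\Lambda_1,\Lambda_2$. Put $\lambda=\operatorname{lk}(K_1,K_2)$.

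**Proposition 6.** Suppose $\Gamma_0,\Lambda_1,\Lambda_2$ are regular. Then each has finitely many discs. For small $h\ne0$ the knot $\Gamma_h$ is regular, and its discs are exactly the following.

- **(a)** One continuation of each disc of $\Gamma_0$, with the same index.
- **(b)** One disc $u$ for each pair $(u_1,u_2)$ of discs of $\Lambda_1,\Lambda_2$, with
$$\operatorname{ind}u=\operatorname{ind}u_1+\operatorname{ind}u_2,\qquad d(u)=d(u_1)+d(u_2)+\lambda.$$

*Proof.*

**Step 1: the discs of a loop.** Choose $y_j,y_j'\in\Lambda_j\setminus \overline B_2$ so that $y_j'$ comes first when one leaves the origin along the $x_1$-axis. Normalise discs by $u(-\infty)=y_j$ and $u(-s_0,0)=y_j'$.

Choose nonnegative bump functions $b=(b_1,b_2)$ on the side $t=0$, supported in disjoint intervals of $\{s<-1\}$. The *augmented problem* for $(u,\mu)\in H^3\times\mathbb R^2$ consists of the two normalisations and (4), with the last condition replaced by
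$$\langle\partial_nu,e_\gamma\rangle=\mu\cdot b .$$
For its solutions, $\operatorname{Im}Q=\pm2|u_s|\,\mu\cdot b$ on the boundary. Define
$$M_0=\int|u_s|\,\mu\cdot b\,ds,\qquad M_1=\int e^{-2s}|u_s|\,\mu\cdot b\,ds.\tag{7}$$
For $u$ near a disc, the map $\mu\mapsto(M_0,M_1)$ is invertible, because $e^{-2s}$ is strictly monotone.

At a disc, the augmented problem has invertible linearisation. To see this, let $(\xi,\dot\mu)$ be in the kernel. Then $\dot Q=O(e^{4s})$ at $-\infty$, and $\dot Q$ decays at $+\infty$. Cauchy's theorem for $\dot Q$ and $e^{-2w}\dot Q$ shows that both moments of $\dot\mu$ vanish. So $\dot\mu=0$. By Lemma 2 and regularity, $\xi$ is an infinitesimal automorphism, and the normalisations force $\xi=0$. Since the index is zero, the linearisation is invertible.

The normalised discs are thus isolated. They form a compact subset of $H^3$ by (F2) and (3), so there are finitely many. Changing $s_0$ only translates them. Fix $s_0$ so large that all of them map $\{s\ge-1\}$ into $B_{1/2}$.

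**Step 2: degeneration.** Every disc of $\Gamma_h$ has a unique parametrisation on $S\cup\{\pm\infty\}$, with a unique $T$, such that
$$-\infty,\ (-s_0,0),\ (T+s_0,0),\ +\infty\quad\longmapsto\quad y_1,\ y_1',\ y_2',\ y_2 .$$
Consider a sequence of discs with $h\to0$, allowing $h=0$. We claim that, along a subsequence, one of the following holds:

- (i) the discs converge smoothly to a disc of $\Gamma_0$, and $T$ is bounded;
- (ii) $T\to\infty$, and $u(s,t)$ and $u(T-s,t)$ converge smoothly on compact subsets of $S^-$ to normalised discs $u_1,u_2$ of the two loops.

By Helly's theorem the boundary parametrisations subconverge pointwise to a monotone map $\varphi$. The harmonic extension of $\Gamma_0\circ\varphi$ has finite energy by (F1), so $\Gamma_0\circ\varphi$ has no jump. Hence $\varphi$ can only jump over $\Lambda_1$, over $\Lambda_2$, or over the whole curve. It takes the values $y_1,y_1',y_2$ at three distinct fixed points. So the only possibility is a jump over $\Lambda_2$ at $+\infty$.

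If there is no jump, the convergence is uniform, and (F1) and (F2) give (i). If there is a jump, the convergence is locally uniform away from $+\infty$, and the limit is a disc of $\Lambda_1$. Also $T\to\infty$, because $y_2'$ lies inside the arc jumped over. The same argument applied to $u(T-s,t)$ completes (ii).

In case (i), the implicit function theorem shows that the discs are eventually those in (a). We now classify the discs in case (ii).

**Step 3: a system that is smooth in $\varepsilon=e^{-T}$.** In case (ii), monotonicity shows that the boundary over $-1\le s\le T+1$ lies on the two straight strands. Put $\theta_h=(2h/\pi)t\,e_3$. Then $u-\theta_h$ satisfies (2) there, so
$$u=\theta_h+v_1(s,t)+v_2(T-s,t),\qquad v_j=\sum_ne^{-ns}a_{j,n}(t).\tag{8}$$
Since $u$ is bounded, $v_j(-1,\cdot)$ is bounded in $L^2$.

Choose a cutoff $\chi(s)$ equal to $1$ for $s\le1/3$ and $0$ for $s\ge2/3$. Write $j'=3-j$. Define $U_j$ on $S^-$ as follows. For $s\le0$, put $U_1=u$ and $U_2(s,t)=u(T-s,t)$. For $s\ge0$, put
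$$U_j=v_j+\chi g_j,\qquad g_j=\theta_h+v_{j'}(T-s,t).$$
Then $U_j\to u_j$ in $H^3$. On $0\le s\le1$ we have
$$g_j=\theta_h+\sum_n\varepsilon^ne^{n(s+2)}\,\Pi_nU_{j'}(2,\cdot).\tag{9}$$
The pair $(U_1,U_2)$ solves the following system with $\mu_1=\mu_2=0$:

- $\Delta U_j=2\chi'\partial_sg_j+\chi''g_j$, where $g_j$ is given by (9);
- for $s\le0$, $(U_j,\mu_j)$ satisfies the augmented boundary conditions and normalisations for $\Gamma_h$;
- for $s\ge0$, $U_j-\chi\theta_h$ satisfies (2).

The two sets of boundary conditions agree near $s=0$. For small $|\varepsilon|$, (9) is a convergent power series of smoothing operators. So the system depends smoothly on $(\varepsilon,h)$ in a full neighbourhood of $(0,0)$. At $(0,0)$ it splits into the two augmented problems.

By Step 1, it has a unique solution $(U_j,\mu_j)(\varepsilon,h)$ near any given pair $(u_1,0),(u_2,0)$. This solution is smooth in $(\varepsilon,h)$.

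For $\varepsilon>0$ the construction can be reversed. The map $v_j=U_j-\chi g_j$ is harmonic on $s\geq0$, satisfies (2), and decays. Formula (8) therefore joins $U_1$ and $U_2$ into one harmonic map $u$ with boundary on $\Gamma_h$. It is conformal exactly when $\mu=(\mu_1,\mu_2)$ vanishes.

**Step 4: the length of the neck.** By (8) and orthogonality of the $E_n$, the flux through the neck is
$$f(\varepsilon,h):=\int_0^{\pi/2}\operatorname{Re}Q\,dt=-\frac{2h^2}{\pi}-4\sum_nn^2\varepsilon^n\langle a_{1,n},a_{2,n}\rangle_{L^2}.$$
The right side is smooth near $(0,0)$.

We claim that $\mu=0$ if and only if $f=0$. If $\mu=0$, then $Q=0$ and so $f=0$. Conversely, let $M_{j0},M_{j1}$ be the moments (7) of $(U_j,\mu_j)$. Cauchy's theorem for $Q$ on each half of the strip gives $M_{j0}=\pm f/2$. Cauchy's theorem for $e^{-2w}Q$ and $e^{2(w-T)}Q$ on the whole strip gives $M_{j1}=O(\varepsilon^2|\mu|)$. So $f=0$ implies $|\mu|\le C\varepsilon^2|\mu|$, and hence $\mu=0$.

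Let $\beta_1,\beta_2>0$ be the constants of Lemma 1 for $u_1,u_2$. The two loops lie along opposite half-axes, so
$$f=-\frac{2h^2}\pi+\varepsilon\,G(\varepsilon,h),\qquad G(0,0)=2\pi\beta_1\beta_2>0,$$
with $G$ smooth. Thus $f=0$ has exactly one small solution,
$$\varepsilon(h)=\frac{h^2}{\pi^2\beta_1\beta_2}\,(1+o(1)).\tag{10}$$

Each pair $(u_1,u_2)$ therefore gives exactly one conformal solution for small $h\ne0$. For $h=0$ it gives none, since $\varepsilon(0)=0$. In particular the discs of $\Gamma_0$ form a compact set, and so there are finitely many.

**Step 5: the geometry of the neck.** Put
$$\rho(s)=\beta_1e^{-s}-\beta_2e^{s-T},\qquad c=2\operatorname{sign}(h)\sqrt{\beta_1\beta_2\varepsilon},\qquad \mathcal H=(\rho\cos t,\rho\sin t,ct,0).$$
Then $\rho=-|c|\sinh(s-s_*)$ for some $s_*$, so $\mathcal H$ is a conformally parametrised helicoid. By (10), $2h/\pi=c(1+o(1))$. By (8), for each $\eta>0$ there is $R$ such that, for small $h$,
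$$|\nabla(u-\mathcal H)|+|\nabla^2(u-\mathcal H)|\le\eta|\nabla \mathcal H|\qquad\text{on the neck }R\le s\le T-R.\tag{11}$$
Outside the neck, $u$ converges smoothly to $u_1$ and $u_2$. So $u$ is immersed, and its boundary runs once monotonically around $\Gamma_h$.

*Index.* For $\mathcal H$ we have $|(\nabla\nu)^\top|^2\le2\operatorname{sech}^2(s-s_*)|\nu|^2$. So for $u$ we have $|(\nabla\nu)^\top|^2\le3|\nu|^2$ on the neck, if $\eta$ is small. Kato's inequality and the Poincaré inequality on $[0,\pi/2]$ give $\int|\nabla^\perp\nu|^2\ge4\int|\nu|^2$ there. Lemma 5 now shows that $u$ is nondegenerate, with index $\operatorname{ind}u_1+\operatorname{ind}u_2$.

*The neck is embedded.* The squared distance between points of $\mathcal H$ with coordinates $(\rho,t)$ and $(\rho',t')$ is
$$(\rho-\rho')^2+2\rho\rho'(1-\cos(t-t'))+c^2(t-t')^2.$$
They are joined within the neck of $\mathcal H$ by a path of length at most
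$$|\rho-\rho'|+\big(\min(|\rho|,|\rho'|)+|c|\big)|t-t'|.$$
Since $|t-t'|\le\pi/2$, this length is at most a universal constant times the distance. (When $\rho\rho'<0$, the squared distance is at least $\rho^2+\rho'^2+c^2(t-t')^2$.) Integrating (11) along such paths shows that $u$ is injective on the neck when $\eta$ is small.

*Double points.* For a small fixed $r$ and all small $h$, the set $u^{-1}(B_r)$ lies in the neck. So $u$ has no double points in $B_r$. Outside $B_{r/2}$ it is $C^1$-close to $u_1\sqcup u_2$. Hence $d(u)=d(u_1)+d(u_2)+u_1\cdot u_2$, where intersections are counted in the topological ball $\Omega\setminus B_r$.

By Lemma 1, $u_1$ and $u_2$ meet $\partial B_r$ in arcs close to two opposite quarter-circles. Their boundaries in $\partial(\Omega\setminus B_r)$ therefore form the oriented smoothing $K_1\cup K_2$. So $u_1\cdot u_2=\lambda$. ∎

### Proof of Theorem B

Write $n(\Lambda)=\sum(-1)^{\operatorname{ind}u}q^{d(u)}$ for a regular loop.

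A disc of type (a) varies through immersions as $h$ crosses $0$, and its framed boundary undergoes one crossing change. The self-linking number is larger by $2$ on the side $K_+$. By (1), $d$ is larger by $1$ there. These discs thus cancel in $N(K_+)-qN(K_-)$, and Proposition 6 gives
$$N(K_+)-qN(K_-)=(1-q)\,q^\lambda\, n(\Lambda_1)\,n(\Lambda_2).\tag{12}$$

Any crossing of any knot diagram can be put in this position by an isotopy. To remove the corners from (12), choose loops $O_1,O_2$ as follows. The loop $O_j$ uses the same half-axes as $\Lambda_j$. It bounds an embedded disc in $\partial\Omega$ that meets $\Lambda_{j'}$ and $O_{j'}$ only at $0$. For example, take a quadrant with a thin finger leaving $\{x_4=0\}$.

By Lemma 3, after a small perturbation outside $B_2$, all four loops and all four curves
$$\Lambda_1\cup\Lambda_2,\quad\Lambda_1\cup O_2,\quad O_1\cup\Lambda_2,\quad O_1\cup O_2$$
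are regular. In the last three the crossing is a Reidemeister I kink, and $\lambda=0$. For these, (12) gives
$$n(\Lambda_1)n(O_2)=N(K_1),\qquad n(O_1)n(\Lambda_2)=N(K_2),\qquad n(O_1)n(O_2)=1.$$
Multiplying the first two gives $n(\Lambda_1)n(\Lambda_2)=N(K_1)N(K_2)$. Therefore
$$N(K_+)-qN(K_-)=(1-q)\,q^\lambda N(K_1)N(K_2).\tag{13}$$

By [LM], the link $K_1\cup K_2$ satisfies
$$(zP_{K_1\cup K_2})|_{z=0}=(a^{-1}-a)\,a^{2\lambda}\,p_{K_1}(a^2)\,p_{K_2}(a^2).$$
So $p$ also satisfies (13). Both invariants equal $1$ on the unknot.

Now induct on the number of crossings of a diagram. The components $K_1,K_2$ of a smoothing have diagrams with fewer crossings. So $N-p$ changes only by a factor $q^{\pm1}$ under a crossing change. Crossing changes unknot the diagram, and hence $N=p$. ∎

## 4. Passing to infinity

### 4.1 The ambient collar

Let $r$ be the distance to the origin of $\mathbb H^4$, and put $x=2e^{-r}$. The hyperbolic metric is $x^{-2}\bar g$, where $\bar g=dx^2+(1-x^2/4)^2g_{S^3}$.

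Parametrise $K$ by arclength $\gamma(s)$, with curvature vector $k$ in $S^3$. To second order, the ambient surface of [FH] is
$$(x,s)\longmapsto\big(x,\ \exp_{\gamma(s)}(\tfrac12x^2k(s))\big).$$
Since $K$ is only $C^{2,\alpha}$, we use Whitney's extension theorem to choose a $C^{2,\alpha}$ collar $\mathcal C$ with this 2-jet along $K$. It is smooth for $x>0$, with derivatives of order $j\ge3$ bounded by $C_jx^{2+\alpha-j}$.

Its hyperbolic second fundamental form is $B=\bar B+\bar g\,(\partial_x)^\perp/x$. Along $K$ we have $\bar B=k\bar g$ and $(\partial_x)^\perp/x=-k$, so the two terms cancel. In hyperbolic norms this gives
$$|\nabla^jB|\le C_j\,x^{1+\alpha}.\tag{14}$$
This is the asymptotic total geodesy of [FH] at our regularity.

Put $K_\delta=\mathcal C\cap\{x=\delta\}$, so that $K_0=K$. For small $\delta>0$, $K_\delta$ is a smooth knot of the same type on a geodesic sphere.

**Lemma 7.** Let $u_i$ be minimal discs whose boundary knots each lie in $\mathbb H^4$ or in $S^3$. Suppose that, in the Euclidean metric of the Poincaré ball, these knots have bounded length and converge uniformly to a Jordan curve.

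After a three-point normalisation, a subsequence converges uniformly in the Euclidean metric on the closed disc. The limit maps the open disc conformally and harmonically into $\mathbb H^4$. The convergence is smooth in the interior, and along arcs where the knots converge smoothly inside $\mathbb H^4$.

*Proof.* We first recall an area bound of Nguyen [N]. The Euclidean metric is $(1+\cosh r)^{-2}$ times the hyperbolic one. The vector field
$$Y=\frac{\sinh r}{2(1+\cosh r)^2}\nabla r$$
has divergence at least $(1+\cosh r)^{-2}$ along every 2-plane, and $|Y|\le\frac12(1+\cosh r)^{-1}$. By the first variation formula, the Euclidean area of $u_i$ is at most half the Euclidean length of its boundary. For an ideal boundary, apply this to an exhaustion.

So the Euclidean energies are bounded, and the Courant–Lebesgue lemma gives equicontinuity on the boundary. A set of small Euclidean diameter has a hyperbolic convex hull of small Euclidean diameter. The same lemma and the convex hull property therefore give equicontinuity on the closed disc.

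The induced metrics have curvature at most $-1$. By the Ahlfors–Schwarz lemma, the $u_i$ are 1-Lipschitz from the Poincaré disc. If the image of one interior point tended to $S^3$, the limit would thus be constant, which it is not. Smooth convergence follows from the local part of (F2). ∎

**Lemma 8.** There are $x_1,C>0$ and a compact $Z\subset\mathbb H^4$ with the following property. For $0\le\delta<x_1/2$, every minimal disc for $K_\delta$ consists of a part in $Z$ and a single embedded normal graph over $\mathcal C\cap\{\delta\le x\le x_1\}$. The graphing section $W$ vanishes on $K_\delta$ and satisfies
$$|\nabla^jW|\le Cx^{1+\alpha},\qquad0\le j\le3.\tag{15}$$

*Proof.* Write $\mathcal C_\delta=\mathcal C\cap\{x\ge\delta\}$.

First, points of these discs near infinity lie within a uniformly bounded distance of $\mathcal C_\delta$. Otherwise, move a sequence of offending points to the origin by isometries. The boundary knots would then shrink to one ideal point, contradicting the convex hull property.

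Next take discs for $K_{\delta_i}$, and points $o_i\in\mathcal C_{\delta_i}$ with $x(o_i)\to0$. In a half-space model, translate and dilate so that $o_i$ is a fixed point at height one. Along a subsequence, $K_{\delta_i}$ converges locally to a horizontal line at a height in $[0,1]$. The collar $\mathcal C_{\delta_i}$ converges smoothly on compact sets to the vertical half-plane $\Pi$ above this line.

Since $K$ is embedded, the rest of the knot escapes to $\infty$. The length of the knot in any Euclidean ball is at most a constant times the radius, so its spherical length stays bounded. Thus Lemma 7 applies in the ball model centred at $o_i$, where $\Pi$ is a round disc.

The limit map lies in $\overline\Pi$, is conformal, and has monotone boundary values of degree one. So it is a conformal diffeomorphism onto $\Pi$. The convergence is uniform on the closed disc and smooth away from the ideal boundary. Hence in any fixed hyperbolic ball about $o_i$, the disc is eventually a single graph over the collar, with $C^5$-norm tending to zero.

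This proves the graph description. It also shows that the local $C^5$-norm of $W$ tends to zero with $x$, uniformly over all discs.

It remains to prove the rate (15). Given $\eta>0$, choose $x_1$ so small that the minimal surface equation reads
$$(\Delta^\perp-2)W=-\operatorname{tr}B+E,\qquad|E|_{C^{1,\alpha}}\le\eta|W|_{C^{3,\alpha}}\ \text{ on unit balls}.$$
On $\mathcal C$ we have $|\nabla x|\le x$ and $\Delta x=o(x)$. So for $\tau>0$, the weight $\omega=(x+\tau)^{1+\alpha}$ satisfies
$$\Delta\omega\le(\alpha(1+\alpha)+o(1))\,\omega,\qquad\text{and}\quad\alpha(1+\alpha)<2.$$

Let $\|W\|$ be the supremum of $\omega^{-1}$ times the local $C^{3,\alpha}$-norm. It is finite because $\tau>0$. Apply the maximum principle to $|W|$, with a multiple of $\omega$ as barrier, and then apply Schauder estimates. With (14) this gives
$$\|W\|\le C'\eta\|W\|+C(x_1).$$
Both constants are independent of $\delta$, $\tau$ and the disc, and $C'$ is also independent of $x_1$. Choose $\eta<1/(2C')$ and let $\tau\to0$. ∎

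**Consequence.** Any sequence of discs for $K_{\delta_i}$, with $\delta_i\ge0$ and $\delta_i\to0$, subconverges to a minimal disc filling $K$ in the sense of §1.

Indeed, Lemma 7 gives a limit, and the limit satisfies (15). Its Euclidean displacement from $\mathcal C$ therefore has $j$-th derivatives $O(x^{2+\alpha-j})$ for $j\le3$. So the surface is $C^{2,\alpha}$ up to $S^3$ and meets it orthogonally. Isothermal coordinates and the Kellogg–Warschawski theorem give the same regularity for its conformal parametrisation.

If the limit is immersed, then the approximating discs are eventually immersed and have the same $d$. This is because Lemma 8 confines branch points and double points to a fixed compact set.

### 4.2 Proof of Theorem A

Let $K$ be regular, and let $\Sigma=\Sigma_0$ be one of its discs. For small $\delta>0$, define $\Sigma_\delta$ by cutting $W$ off to zero between $x=4\delta$ and $x=2\delta$, and discarding $\{x<\delta\}$. This surface has boundary $K_\delta$ and uniformly bounded geometry. By (14) and (15), its mean curvature is $O(\delta^{1+\alpha})$ in $C^{0,\alpha}$. Its Jacobi operator is $L_\delta=-\Delta^\perp+2+o(1)$ as $x\to0$, uniformly in $\delta$.

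We claim that for small $\delta\geq0$,
$$\|\nu\|_{C^{2,\alpha}}\le C\|L_\delta\nu\|_{C^{0,\alpha}}\tag{16}$$
for all $\nu$ vanishing on the boundary, or at infinity when $\delta=0$.

If not, Schauder estimates give $\delta_i\to0$ and fields with $\sup|\nu_i|=1$ and $L_{\delta_i}\nu_i\to0$. By the maximum principle, the supremum is attained in a fixed compact set. A subsequence therefore converges to a nonzero bounded Jacobi field $\nu$ on $\Sigma$. Near infinity $\Delta|\nu|\ge|\nu|$. Compare $|\nu|$ with $Cx+\tau x^{-1/2}$ and let $\tau\to0$. This gives $|\nu|\le Cx$, so $\nu\in L^2$, contradicting nondegeneracy.

By (16), there is at most one minimal normal graph over $\Sigma_\delta$, with these boundary values, in a $C^{2,\alpha}$-ball of fixed small radius. For small $\delta>0$, the contraction mapping theorem gives one such graph, with norm tending to zero. For $\delta=0$ it is $\Sigma$ itself.

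Now take any sequence of discs for $K_{\delta_i}$, with $\delta_i\ge0$ and $\delta_i\to0$. It subconverges to some disc $\Sigma$ filling $K$. By smooth convergence on compact sets and by (15), its members are eventually graphs over $\Sigma_{\delta_i}$ with norm tending to zero. So they are the graphs just described.

Taking $\delta_i=0$ shows that $K$ has finitely many discs. Taking $\delta_i>0$ shows that, for small $\delta$, the discs of $K_\delta$ correspond bijectively to those of $K$, with the same $d$.

Lemma 5 applies, because $L=-\Delta^\perp+2+o(1)$ on the collars. So $K_\delta$ is regular and the bijection preserves indices. Theorem B for the geodesic ball $\{x\ge\delta\}$ now gives Theorem A. ∎

### 4.3 Proof of Corollary C

The lower bound in (1) follows from Theorem A. For the $(2,2n+1)$ torus knots, (13) gives $p_n=qp_{n-1}+(1-q)q^n$. Hence $p_n=(n+1)q^n-nq^{n+1}$.

For (2), relation (13) shows that $p_K(1)=1$ and $p_K'(1)=0$ for every knot. If all coefficients were nonnegative, this would force $p_K=1$. So some coefficient is negative, and some disc has odd index.

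For (3), approximate $K_\delta$ by regular knots on the same geodesic sphere. Theorem B and (F2) give a disc for $K_\delta$ that is either branched, or immersed with $d(u)=d$. Let $\delta\to0$ and apply the consequence of Lemma 8. ∎
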